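\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\mm}{{\mathsf m}}
\newcommand{\ee}{{\mathsf e}}
\newcommand{\dd}{\,\mathrm{d}}
\let\pa\partial
\let\na\nabla
\let\eps\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Cross diffusion from nongradient lattice dynamics]{Derivation of cross-diffusion systems from nongradient lattice dynamics with unknown invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

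\begin{abstract}
Cross-diffusion systems are obtained as the hydrodynamic limit of stochastic lattice dynamics with several conserved quantities, which take values in a compact convex set. The microscopic current is the sum of a linear Fickian part and an arbitrary small, smooth, local random term with a reflection symmetric law. The size and the range of this term stay fixed in the limit. Detailed balance, the gradient condition, monotonicity, and information on the invariant measures are not required. The limit holds with an algebraic rate, in every dimension and for all initial configurations. Moreover, pathwise local equilibrium is proved, and the translation invariant stationary measures are classified. The proof is an induction on scales in which the diffusion tensor is corrected at each step.
\end{abstract}

\maketitle

\section{Introduction}

We derive cross-diffusion systems from conservative stochastic lattice dynamics whose invariant measures are not known. The macroscopic equations are
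\begin{equation}\label{1.pde}
  \pa_t v_i=\diver\bigg(\sigma_i\na v_i+\sum_{j=1}^n A_{ij}(v)\na v_j\bigg)
  \quad\mbox{in }\R^d,\ t>0,\ i=1,\ldots,n,
\end{equation}
where $d\ge1$, the vector $v=(v_1,\ldots,v_n)$ contains the conserved densities, $\sigma_i>0$ are constants, and $A_{ij}(v)\in\R^{d\times d}$. We abbreviate the flux by $(\sigma+A(v))\na v$.

The microscopic densities $u_t(x)\in\R^n$ live on $\Z^d$ and evolve in discrete time according to
\begin{equation}\label{1.lat}
  u_{t+1}=u_t+\diver_1\big(\sigma\na_1u_t+J(u_t,\omega_t)\big).
\end{equation}
Here $(\na_1u)_l(x)=u(x+e_l)-u(x)$ and $\diver_1F(x)=\sum_{l=1}^d(F_l(x)-F_l(x-e_l))$. The current $J(u,\omega)(x)\in\R^{n\times d}$ is a nonlinear function of all species and of the noise $\omega$ near $x$. Thus both the mean current and the intensity of its fluctuations depend on the local state.

It is expected that a local conservative dynamics with reflection symmetry, away from phase transitions, has one steady state for each value of the conserved densities and obeys a nonlinear diffusion equation on large scales; see \cite{GLMS90,GLS90,Spo91}. Proving this without special structure is a long-standing problem, even for weak interactions. Generically, detailed balance fails, and the mean current is not the discrete gradient of a local function. The steady states are then not explicit, and they are predicted to have long-range correlations \cite{GLMS90,GLS90}.

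We solve this problem for \eqref{1.lat} when $J$ is smooth and small. No parameter of the dynamics is scaled. We construct a tensor $A$ and stationary solutions $\Xi_t(x;c)$ to \eqref{1.lat} with mean $c\in\R^n$. Our main result is the estimate
\begin{equation}\label{1.main}
  \E\big|u_t(x)-\Xi_t\big(x;v(t,x)\big)\big|\le Ct^{-\delta},\qquad t\ge1,\ x\in\Z^d,
\end{equation}
where $v$ solves \eqref{1.pde} with the same initial datum as $u$. The constants $C$ and $\delta>0$ do not depend on this datum.

The obstacle is that $\diver_1J$ carries only one derivative, so diffusive rescaling amplifies it. We compare \eqref{1.lat} with an intermediate system of the form \eqref{1.pde} on a length scale $\ell$, and we pass to the scale $\ell^{1+\gamma}$ by expanding the mean flux error around constant states. The zeroth-order term vanishes by symmetry, the first-order term is absorbed in $A$, and the remainder and the fluctuations contract. The expansion costs derivatives with respect to the initial state. To compensate for this, we carry along many derivatives and let their bounds grow slowly with $\ell$. No comparison principle or entropy structure is used.

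Let us describe the earlier work. The entropy methods of Guo, Papanicolaou, and Varadhan \cite{GPV88} and of Yau \cite{Yau91}, and Varadhan's nongradient method \cite{Var93}, start from an explicit family of invariant measures; see \cite{KiLa99}. The same holds for the nonreversible extension \cite{Kom98}, the quantitative theory \cite{FGW24}, and the recent treatment of a large class of gradient models in \cite{FGHS26}. Cross-diffusion systems were derived from reversible dynamics by Quastel \cite{Qua92} and Seo \cite{Seo18}. In other derivations, the number of particles in the interaction range diverges, so that the coefficients are of mean-field type \cite{DDD19,Oel89}. Explicit invariant measures can be avoided for attractive systems with one conservation law in the hyperbolic scaling \cite{BGRS06}.

The closest result is due to Bricmont and Kupiainen \cite{BrKu13}. They study a scalar equation of the type \eqref{1.lat}, driven by a chaotic map lattice, and prove linear diffusion of a small, localized amount of energy. Kupiainen \cite[Section 9]{Kup10} names the passage beyond the zero energy state as the first open problem for these models. We treat arbitrary profiles and any number of conservation laws, and we obtain the nonlinear limit. Our noise is independent in time, whereas \cite{BrKu13} allows for correlations. To our knowledge, no hydrodynamic limit has been published for nonlinear nongradient systems with several conservation laws and unknown invariant measures. The renormalization scheme is in the spirit of \cite{BrKu13,BKL94}, the use of smoothing and interpolation against a loss of derivatives goes back to Nash and Moser \cite{Mos66}, and the scale invariant fixed-point argument for \eqref{1.pde} is similar to that of Koch and Lamm \cite{KoLa12}.

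Section \ref{sec.main} contains the hypotheses and the theorems. The flow of \eqref{1.pde} is analyzed in Section \ref{sec.pde}. The induction on scales is carried out in Section \ref{sec.rg}, and the limit theorems are deduced from it in Section \ref{sec.lim}. Section \ref{sec.ex} presents a class of population models to which the results apply. Some elementary inequalities are collected in the appendix.

\section{Assumptions and main results}\label{sec.main}

We write $\tau_xh=h(x+\cdot)$ and $\check h(x)=h(-x)$. The integer $k$ below is an absolute constant, fixed in \eqref{4.par}. Our hypotheses are as follows.

\begin{enumerate}[({A}1)]
\item \textbf{State space:} $0<\sigma_i<1/(2d)$, and $\cD\subset\R^n$ is compact and convex with nonempty interior. For every value of the noise, \eqref{1.lat} maps $\cX=\cD^{\Z^d}$ into itself.
\item \textbf{Noise:} The variables $\omega_t(x)$, $t\in\Z$, $x\in\Z^d$, are independent and identically distributed, with values in some measurable space.
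\item \textbf{Current:} $J(u,\omega)(x)=J(\tau_xu,\tau_x\omega)(0)$, and $J(u,\omega)(0)$ is a measurable function of $(u(y),\omega(y))_{|y|\le r_0}$ which is of class $C^k$ in $u$. The supremum over $\omega$ of its $C^k$ norm is denoted by $\|J\|_{C^k}$.
\item \textbf{Symmetry:} The random maps $u\mapsto J(\check u,\omega_0)$ and $u\mapsto\check J(u,\omega_0)$ have the same law, where $\check J_l(x)=-J_l(-x-e_l)$.
\end{enumerate}

\begin{remark}[Discussion]\rm
Without (A4), the mean current at constant density need not vanish, and the natural scaling is hyperbolic. No further lattice symmetry is needed. The map \eqref{1.lat} need not preserve any order, even if $n=1$, and constants need not be stationary. The results are perturbative, and we have not optimized $k$ or the rates. They do not cover lattice gases with discrete occupation numbers, because we differentiate the dynamics with respect to the initial state.
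\qed
\end{remark}

Some notation is needed. A lattice function is identified with the step function that is constant on the unit cubes centered at the lattice points. For a lattice vector field $F$, we let $F_l$ be affine in $y_l$ on the cube around $x$, with the values $F_l(x-e_l)$ and $F_l(x)$ on the two faces orthogonal to $e_l$. Then $\diver_1F=\diver F$. The solution to \eqref{1.lat} with $u_0=u$ is
$$
  \Phi_t(u)=u+\diver\cJ_t(u),\qquad \cJ_t(u)=\sum_{s=0}^{t-1}\big(\sigma\na_1u_s+J(u_s,\omega_s)\big).
$$
Derivatives with respect to $u$ are denoted by $D$. Let $G_r=e^{r^2\Delta}$ be the Gaussian average on the scale $r$. For $L>0$ and $\alpha\ge0$, we set
$$
  |h|_L=\operatorname*{ess\,sup}_{y\in\R^d}e^{-|y|/L}|h(y)|,\qquad
  |h|_{L,\alpha}=\sup_{0<r\le L}(r/L)^\alpha|G_rh|_L,\qquad |h|_L^-=|h|_{L,1/2}.
$$
The norms $|\cdot|_{L,0}$ and $|\cdot|_L$ are equivalent. On bounded subsets of $L^\infty(\R^d)$, the norm $|\cdot|_1^-$ metrizes weak* convergence. Finally, let $M=2\max_{c\in\cD}|c|$, where $\R^n$ carries the maximum norm.

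We begin with the macroscopic system.

\begin{theorem}[Existence for the macroscopic system]\label{thm.pde}
There exists $\delta_0>0$ such that, if $\|A\|_{C^2(\R^n)}\le\delta_0$ and $\|u\|_\infty\le M$, system \eqref{1.pde} has a global mild solution $v(t)=S_t^Au$ with initial datum $u$. It is unique in the ball specified in Section \ref{sec.pde}, and
$$
  \|S_t^Au\|_\infty\le2\|u\|_\infty,\qquad \|S_t^Au-S_t^{A'}u\|_\infty\le C\|A-A'\|_{C^2}.
$$
If $\|u\|_\infty\le M/2$, then $\sqrt t\,|\na v|+t|\na^2v|+t|\pa_tv|\le C$.
\end{theorem}

We omit the superscript $A$ when no confusion can arise.

\begin{theorem}[Hydrodynamic limit]\label{thm.hydro}
Let {\rm(A1)--(A4)} hold. There exists $\eps>0$, depending only on $d$, $n$, $\sigma$, $\cD$, and $r_0$, with the following property. If $\|J\|_{C^k}\le\eps$, there is a tensor $A$ with $\|A\|_{C^2}\le\delta_0$ such that
\begin{equation}\label{2.hydro}
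  \E|\Phi_t(u)-S_tu|_N^-\le CN^{-1/50}\qquad\mbox{for all }u\in\cX,\ N\ge1,\ 0\le t\le N^2.
\end{equation}
In particular, if $u^N\in\cX$ and $u^N(N\cdot)\rightharpoonup v_0$ weakly*, then $\Phi_{\lfloor N^2\tau\rfloor}(u^N)(N\cdot)\rightharpoonup S_\tau v_0$ weakly* in probability for every $\tau>0$. The flow $S_\tau$ preserves the set of $\cD$-valued functions. For $c\in\cD$, $P\in\R^{n\times d}$, and $\lambda_P(x)=Px$,
\begin{equation}\label{2.resp}
  (\sigma+A(c))P=\lim_{t\to\infty}\frac1t\,\E\big(D\cJ_t(c)\lambda_P\big)(0).
\end{equation}
\end{theorem}

The last theorem describes the solution on the microscopic scale.

\begin{theorem}[Local equilibrium]\label{thm.loc}
Let the hypotheses of Theorem \ref{thm.hydro} hold and let $c\in\cD$. As $s\to-\infty$, the solution to \eqref{1.lat} started from the constant $c$ at time $s$ converges in $L^1(\mathbb P)$, at every $(t,x)$, to a space-time stationary solution $\Xi_t(x;c)$ with mean $c$. Estimate \eqref{1.main} holds for all $u_0\in\cX$, with $v(t)=S_tu_0$ and $\delta=10^{-4}$.

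Let $\pi_c$ be the law of $\Xi_0(\cdot\,;c)$. Started from any translation ergodic law on $\cX$ with mean $c$, the dynamics converges weakly to $\pi_c$. The translation invariant stationary measures on $\cX$ are exactly the mixtures of the measures $\pi_c$.
\end{theorem}

\section{Proof of Theorem \ref{thm.pde}}\label{sec.pde}

We construct the solution by a fixed-point argument and then estimate its derivatives with respect to the initial datum.

{\em Step 1: Estimates for the heat equation.}
Let $t_*=16k^4$, $0\le b\le k+1$, and $0\le\alpha\le3/4$. We define
\begin{align*}
  [F]_{t,b}&=\sup_{y}e^{-b|y|}\bigg(|F(y)|+\sup_{0<|z|\le\sqrt t}\frac{t^{1/4}|F(y+z)-F(y)|}{|z|^{1/2}}\bigg),\\
  \|F\|_{Y(\alpha,b)}&=\sup_{0<t\le t_*}t^{(1+\alpha)/2}[F(t)]_{t,b},\\
  \|w\|_{X(\alpha,b)}&=\sup_{0<t\le t_*}t^{\alpha/2}[w(t)]_{t,b}+\|\na w\|_{Y(\alpha,b)}.
\end{align*}
Multiplication is bounded from $X(\alpha,b)\times Y(\alpha',b')$ to $Y(\alpha+\alpha',b+b')$. We claim that
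\begin{equation}\label{3.heat}
  \|e^{t\sigma\Delta}h\|_{X(\alpha,1)}\le C|h|_{1,\alpha},\qquad
  \bigg\|\int_0^te^{(t-s)\sigma\Delta}\diver F(s)\dd s\bigg\|_{X(\alpha,b)}\le C\|F\|_{Y(\alpha,b)}.
\end{equation}
The first bound follows by splitting off a factor $G_r$, with $r\le1$ comparable to $\sqrt t$, from the heat kernel. For the second one, let $\|F\|_{Y(\alpha,b)}=1$. If $s<t/2$, the $j$th spatial derivative of the integrand is at most $Ce^{b|y|}t^{-(j+1)/2}s^{-(1+\alpha)/2}$, which is integrable in $s$. If $s>t/2$, we use the H\"older bound and the fact that derivatives of the heat kernel have mean zero. This gives the bound
$$
  Ce^{b|y|}(t-s)^{-j/2-1/4}\,t^{-3/4-\alpha/2},
$$
which is integrable for $j=0,1$. For an increment of the gradient over a distance $|z|$, we take $j=1$ if $t-s\le|z|^2$ and $j=2$ otherwise. This proves \eqref{3.heat}. If $\alpha=b=0$, the norms are scale invariant, so $t_*=\infty$ is allowed. In this case, $\|e^{t\sigma\Delta}u\|_{X(0,0)}\le C_0\|u\|_\infty$.

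{\em Step 2: Existence.}
Take $t_*=\infty$ and consider the ball $\|v\|_{X(0,0)}\le3C_0M$. On this ball, the map $v\mapsto A(v)\na v$ into $Y(0,0)$ vanishes at zero and has Lipschitz constant $C\|A\|_{C^2}$. For small $\delta_0$, the contraction principle yields a unique mild solution in the ball and the first two estimates of the theorem. Time shifts do not increase the norm, so uniqueness gives the semigroup property. We have
$$
  S_tu=u+\diver I_t(u),\qquad I_t(u)=\int_0^t(\sigma+A(v))\na v\dd s,
$$
and $I_{t+s}(u)=I_t(u)+I_s(S_tu)$ for $\|u\|_\infty\le M/2$.

{\em Step 3: Derivatives of the flow.}
For $\nu\ge1$, we call $A\in C_b^\infty$ {\em $\nu$-admissible} if $\|A\|_{C^2}\le\delta_0$ and $|D^mA|\le\nu^{m-2}$ for $3\le m\le k+2$. States $h$ and fluxes $Q$ are measured locally by
$$
  \mm_L(h)=\operatorname*{ess\,sup}_{|y|\le L}|h(y)|,\qquad
  \ee_L(Q)=\frac1L\mm_L(G_LQ)+\sup_{0<r\le L}\Big(\frac rL\Big)^{1/2}\mm_L(G_r\diver Q).
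$$

\begin{lemma}\label{lem.flow}
Let $A$ be $\nu$-admissible, $\|u\|_\infty\le M$, $L\le L'\le4k^2L$, $0<t\le(L')^2$, and $1\le m\le k+1$. Let $\alpha_1,\ldots,\alpha_m\in[0,1/2]$ have sum $\alpha\le3/4$. Set
$$
  w=D^mS_t(u)[h_1,\ldots,h_m],\quad W=D^mI_t(u)[h_1,\ldots,h_m],\quad \Theta=\nu^{m-1}\prod_{i=1}^m|h_i|_{L,\alpha_i}.
$$
Then
\begin{align}
  |w(y)|+\sqrt t\,|\na w(y)|+|W(y)|/\sqrt t&\le C\Theta\,(L^2/t)^{\alpha/2}e^{m|y|/L},\label{3.flow}\\
  \ee_{L'}(W)&\le C\Theta\,(L^2/t)^{(2\alpha-1)_+/4}.\label{3.flux}
\end{align}
Let $A'$ be $\nu$-admissible too, with $|D^j(A'-A)|\le\zeta\nu^j$ for $0\le j\le k+2$. Then, for $0\le m\le k$, the same bounds hold for $S^{A'}-S^A$ and $I^{A'}-I^A$, with $\zeta\nu^{m+1}$ in place of $\nu^{m-1}$.
\end{lemma}

\begin{proof}
By scaling, we may take $L=1$. The implicit function theorem shows that the solution $v$ depends smoothly on $u\in L^\infty$. Its derivatives solve
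$$
  \pa_tw=\diver\big(\sigma\na w+A(v)\na w+DA(v)[w]\na v+F\big).
$$
For $m=1$, we have $F=0$ and $w(0)=h_1$. For $m\ge2$, we have $w(0)=0$, and $F$ is a sum of terms $D^iA(v)[w_1,\ldots,w_i]\na w_0$. Here $w_1,\ldots,w_i$ are derivatives of $v$ of positive order, $w_0$ is $v$ or a derivative of $v$, and the orders are less than $m$ and add up to $m$. These equations also define the derivatives in unbounded directions.

The operator $w\mapsto A(v)\na w+DA(v)[w]\na v$ has norm at most $C\delta_0$ from $X(\alpha,m)$ to $Y(\alpha,m)$. By \eqref{3.heat}, it can be absorbed if $\delta_0$ is small, independently of $\nu$. Since $[D^iA(v(t))]_{t,0}\le C\nu^{i-1}$ for $i\ge1$, induction on $m$ gives $\|F\|_{Y(\alpha,m)}+\|w\|_{X(\alpha,m)}\le C\Theta$. Integrating the flux in time, we obtain \eqref{3.flow}.

The first part of $\ee_{L'}(W)$ is bounded directly by \eqref{3.flow}. To estimate $G_r\diver W$, we use the bound for $W$ if $r\ge\sqrt t$. If $r\le\sqrt t$, we use the bound for $w$ together with $\diver W=w-w(0)$. This yields \eqref{3.flux}.

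For the last claim, we differentiate once more along the admissible family $A+\theta(A'-A)$. The new source terms contain $D^i(A'-A)(v)$, whose $[\,\cdot\,]_{t,0}$ norm is at most $C\zeta\nu^{i+1}$. The same induction applies, starting at $m=0$.
\end{proof}

Translation invariance gives $\pa_lS_tu=DS_{t/2}(S_{t/2}u)\pa_lS_{t/2}u$. Hence \eqref{3.flow} with $m=1$ and $\alpha=0$ implies $|\na^2v|\le C/t$, and the bound for $\pa_tv$ follows from the equation. For $m=1$, the constants do not depend on $\nu$. By mollifying $A$, these bounds extend to all $A$ with $\|A\|_{C^2}\le\delta_0$, and so does the estimate
\begin{equation}\label{3.weak}
  |S_tu-S_tu'|_L\le C(L^2/t)^{1/4}|u-u'|_L^-,\qquad 0<t\le L^2.
\end{equation}
Theorem \ref{thm.pde} is proved.

\section{Comparison of the lattice dynamics and the PDE}\label{sec.rg}

We fix the exponents
\begin{equation}\label{4.par}
  \kappa=\frac1{20},\quad\gamma=\frac\kappa{100},\quad\mu=\frac\gamma{1000},\quad k=\frac1{\gamma\mu},\quad
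  q=\Big\lceil\frac{10d}{\beta\gamma}\Big\rceil,\quad p=kq,
\end{equation}
where the small number $\beta>0$ is chosen below. We set $p_m=p/\max\{m,1\}$ and write $\|\cdot\|_s$ for the norm of $L^s(\mathbb P)$, $s<\infty$. The flux error
$$
  Q_t=Q_t^A=\cJ_t-I_t^A\qquad\mbox{satisfies}\qquad \diver Q_t=\Phi_t-S_t^A .
$$

Let $\ell$ be a positive integer, $T=\ell^2$, and $\nu=\ell^\mu$. We say that $H(\ell,A)$ holds if $A$ is $\nu$-admissible and if, for all $u\in\cX$, all lattice functions $h$ of polynomial growth, and all integers $0\le t\le T$,
\begin{align}
  \|\ee_\ell(Q_t(u))\|_q&\le\ell^{-\kappa},\tag{H1}\\
  \|\ee_\ell(D^mQ_t(u)h^m)\|_{p_m}&\le\ell^{-\kappa/2}\nu^m|h|_\ell^m,\qquad 0\le m\le k,\tag{H2}\\
  \|\mm_\ell(D\Phi_T(u)h)\|_p&\le\ell^\beta|h|_\ell^-+\ell^{-\kappa/4}|h|_\ell,\tag{H3}\\
  \|\mm_\ell(D^m\Phi_T(u)h^m)\|_{p_m}&\le\nu^{m-1}|h|_\ell^m,\qquad 2\le m\le k.\tag{H4}
\end{align}
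Condition (H3) says that the dynamics forgets the fine structure of its initial state. By translation invariance, the four bounds hold around every lattice point. By polarization, they hold up to a constant for distinct directions $h_1,\ldots,h_m$. By conditioning, they apply to random $u$ and $h$ that are independent of the noise involved.

\begin{lemma}[First scale]\label{lem.start}
For every sufficiently large $\ell$, there exists $\eps>0$ such that $H(\ell,0)$ holds if $\|J\|_{C^k}\le\eps$.
\end{lemma}

\begin{proof}
First, let $J=0$. Each component of $\Phi_1$ is the convolution with a lazy random walk step, and $\Phi_t$ and $S_t$ are bounded in $|\cdot|_\ell$, uniformly for $t\le T$. On smooth functions, $\Phi_1-S_1$ is bounded by fourth derivatives. Telescoping and summing $(r^2+s)^{-2}$ over $s\ge0$, we find that
$$
  |G_r(\Phi_t-S_t)h|_\ell\le C\min\{1,r^{-2}\}|h|_\ell,\qquad r\le\ell .
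$$
The interpolated lattice derivative is $\pa_l$ composed with the convolution by an even hat function in $y_l$. Therefore each time step contributes at most $C\ell^{-3}|h|_\ell$ to $|G_\ell Q_th|_\ell$. It follows that $\ee_\ell(Q_th)\le C\ell^{-1/2}|h|_\ell$.

The standard gradient bound for the lazy walk gives $|\na_1\Phi_Th|_\ell\le C\ell^{-1}|h|_\ell$. With $r=\sqrt\ell$, we infer that
$$
  |\Phi_Th|_\ell\le|G_rS_Th|_\ell+C\ell^{-1/2}|h|_\ell\le C|h|_\ell^-+C\ell^{-1/2}|h|_\ell .
$$
All higher derivatives vanish. Thus, for large $\ell$, (H1)--(H4) hold with an extra factor $1/2$ on the right. For fixed $\ell$ and general $J$, the maps $\cJ_t$, $t\le T$, have finite range and differ from the linear ones by $O(\|J\|_{C^k})$ in $C^k$, uniformly in the noise. The lemma follows.
\end{proof}

\begin{proposition}[Next scale]\label{prop.step}
There exists $\ell_*$ with the following property. Let $\|J\|_{C^k}\le1$, $\ell\ge\ell_*$, $\|A\|_{C^2}\le\delta_0/2$, and let $H(\ell,A)$ hold. Set $K=\lceil\ell^\gamma\rceil$ and $\ell'=K\ell$. Then $H(\ell',A')$ holds for some $A'$ with $\|A'-A\|_{C^2}\le\ell^{-\kappa/2}$.
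\end{proposition}

The proof takes the rest of this section. We write $X\preceq Y$ if $X\le C\ell^{c\beta}Y$, where $c$ depends only on $k$ and $C$ does not depend on $\ell$ or $J$. Finitely many such estimates occur. We choose $\beta$ so small that $c\beta\le\gamma\mu/8$ in all of them. For large $\ell$, every factor hidden in $\preceq$ is then at most $K^{\mu/4}$. We abbreviate
$$
  \rho=\ell\log^2\ell,\quad L=\frac{\ell'}{4k^2},\quad \nu_1=K^{\mu/4}\nu,\quad \bar\nu=K^{\mu/2}\nu,\quad \eta=\ell^{-\kappa}\bar\nu^2,
$$
and note that $\bar\nu\le K^{1/500}$ and $\ell^{-\kappa/8}\le K^{-12}$.

Two simple facts are used repeatedly. First, let $1\le\Lambda\le\ell'$, $s\ge q$, and let $Z_x\ge0$ satisfy $\|Z_x\|_s\le ze^{|x|/(2\Lambda)}$ for $x\in\Z^d$. Summing the $s$th powers gives
\begin{equation}\label{4.union}
  \Big\|\sup_xe^{-|x|/\Lambda}Z_x\Big\|_s\le C(\ell')^{d/q}z\le CK^{\beta/5}z\preceq z .
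\end{equation}
This turns local moment bounds into bounds for weighted norms. Second,
\begin{equation}\label{4.scale}
  \ee_{\ell'}(Q)+|\diver Q|_L^-\le CK^{-1/2}\sup_xe^{-|x|/L}\ee_\ell(\tau_xQ).
\end{equation}
Indeed, for $r\le2\ell$, the gain comes from the weight $(r/\ell')^{1/2}$. For $r\ge2\ell$, we split off $G_\ell$ from $G_r$ and let the divergence act on the remaining kernel, which produces a factor $\ell/r$.

\medskip
{\em Step 1: The new coefficient.}
We apply Lemma \ref{lem.interp} to (H1) and to (H2) with $m=k$, using $p_k=q$ and $\ell^{\kappa/k}\le K^{\mu/4}$. This gives
\begin{equation}\label{4.old}
  \|\ee_\ell(D^mQ^A_t(u)h^m)\|_q\le C\ell^{-\kappa}\nu_1^m|h|_\rho^m,\qquad 0\le m\le k,
\end{equation}
at first with $\|h\|_\infty$ instead of $|h|_\rho$. To obtain the stated form, we split $h$ at $|x|=\rho$. The inner part is bounded by $C|h|_\rho$. The outer part has $|\cdot|_\ell$ norm at most $Ce^{-\log^2\ell}|h|_\rho$, and (H2) applies to all terms containing it.

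For a flux $Q$, we introduce the regularization
$$
  \widetilde Q=G_{2\ell}Q-\int_0^{4T}\na e^{s\Delta}\diver Q\dd s,\qquad\mbox{so that}\quad\diver\widetilde Q=\diver Q .
$$
Let $E=\sup_xe^{-|x|/\ell}\ee_\ell(\tau_xQ)$. On the ball of radius $\ell$, we have $|\na^je^{s\Delta}\diver Q|\le Cs^{-j/2}(T/s)^{1/4}E$. Using this for $j=1,2$ and splitting the integral at $s=|y|^2$, we obtain
\begin{equation}\label{4.reg}
  |\widetilde Q(0)|\le C\ell E,\qquad |\widetilde Q(y)-\widetilde Q(0)|\le C(\ell|y|)^{1/2}E\quad\mbox{for }|y|\le\ell .
\end{equation}

A superscript $j$ on $\Phi$ or $Q$ means that the noise is taken from time $(j-1)T$ on. We consider the mean flux error in the second time block,
$$
  F^A(u)=\E\,\widetilde Q_T^{A,2}\big(\Phi_T^1(u)\big).
$$
The two blocks are independent. Hence the chain rule, \eqref{4.old}, (H3), (H4), \eqref{4.union}, and \eqref{4.reg} give
\begin{equation}\label{4.FA}
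  |(D^mF^A(u)h^m)(0)|\preceq\ell^{1-\kappa}\nu_1^m|h|_{2k\rho}^m,\qquad 0\le m\le k .
\end{equation}
For $c\in\cD$, define the tensor $B(c)$ by $B(c)P=T^{-1}(DF^A(c)\lambda_P)(0)$. Then $|D^mB|\preceq\ell^{-\kappa}\nu_1^{m+1}$ for $m\le k-1$. Lemma \ref{lem.smooth} provides $\widehat B\in C_b^\infty(\R^n)$ such that
\begin{equation}\label{4.B}
  |D^m\widehat B|\le\ell^{-\kappa}\bar\nu^{m+1}\quad(m\le k+2),\qquad |B-\widehat B|\le\ell^{-\kappa}K^{-1}\quad\mbox{on }\cD .
\end{equation}
We set $A'=A+\widehat B$. This tensor is $\bar\nu$-admissible, and $\|A'-A\|_{C^2}\le\ell^{-\kappa/2}$.

From here on, $S$, $I$, $Q$, and $F$ refer to $A'$. Let $\Gamma_t=I_t^{A'}-I_t^A$. By Lemma \ref{lem.flow}, $\ee_\ell(D^m\Gamma_t(u)h^m)\le C\eta\bar\nu^m|h|_\ell^m$ for $t\le T$. Together with \eqref{4.old} and (H2), this yields, for $0\le m\le k$ and $t\le T$,
\begin{align}
  \|\ee_\ell(D^mQ_t(u)h^m)\|_q&\le C\eta\bar\nu^m|h|_\rho^m,\label{4.sharp}\\
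  \|\ee_\ell(D^mQ_t(u)h^m)\|_{p_m}&\le C\ell^{-\kappa/2}\bar\nu^m|h|_\ell^m.\label{4.high}
\end{align}
As in \eqref{4.FA}, it follows that
\begin{equation}\label{4.F}
  |(D^mF(u)h^m)(0)|\preceq\ell\eta\bar\nu^m|h|_{2k\rho}^m .
\end{equation}

We claim that, for all $c\in\cD$,
\begin{equation}\label{4.cancel}
  F(c)(0)=0,\qquad |(DF(c)\lambda_P)(0)|\le CT\eta K^{-1}|P| .
\end{equation}
By (A4) and the reflection invariance of \eqref{1.pde}, the vector field $F(c)$ is odd, which proves the first claim. For the second one, we write
$$
  (DF(c)\lambda_P)(0)=TB(c)P-\E\big(D\widetilde\Gamma_T(\Phi_T(c))[D\Phi_T(c)\lambda_P]\big)(0).
$$
The constant $c$ solves \eqref{1.pde}, the function $Py$ solves the linearization at $c$, and the step function $\lambda_P$ differs from $Py$ by $O(|P|)$. By \eqref{4.high}, the fields $g=\Phi_T(c)-c$ and $g=(D\Phi_T(c)\lambda_P-Py)/(\ell|P|)$ therefore satisfy
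$$
  \big\||\tau_xg|_\ell^-\big\|_q\preceq\bar\nu\ell^{-\kappa/2}(1+|x|/\ell).
$$
We replace first the direction $D\Phi_T(c)\lambda_P$ by $Py$ and then the base point $\Phi_T(c)$ by $c$. By Lemma \ref{lem.flow} with $\alpha_1=1/2$ and by \eqref{4.reg}, the error is $\preceq T\eta\bar\nu^3\ell^{-\kappa/2}|P|$. Since $D\Gamma_T(c)[Py]$ is the constant field $T\widehat B(c)P$, the claim follows from \eqref{4.B}.

\medskip
{\em Step 2: The effect of one block.}
Fix $u\in\cX$ and set $u_j=\Phi_{jT}(u)$ and $v_j=S_{jT}u$. Until the end of the section, the index counts blocks, and $\cF_j$ is generated by the noise before time $jT$. For $0\le s\le(\ell')^2$, let
$$
  X_s^j(w)=Q_T^j(w)+I_s(\Phi_T^j(w))-I_s(S_Tw).
$$
Let $t=j_*T+t_0\le(\ell')^2$ with $0\le t_0<T$. The additivity of the fluxes gives
\begin{equation}\label{4.tele}
  Q_t(u)=\sum_{j=1}^{j_*}X^j_{t-jT}(u_{j-1})+Q_{t_0}^{j_*+1}(u_{j_*}).
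\end{equation}
We show that, for deterministic $w\in\cX$, $|h|_{2kL}\le1$, and $0\le m\le k$,
\begin{equation}\label{4.block}
\begin{aligned}
  \|\ee_{\ell'}(D^mX^j_s(w)h^m)\|_{p_m}&\preceq K^{-1/2}\ell^{-\kappa/2}\bar\nu^m,\\
  \|\ee_{\ell'}(D^mX^j_s(w)h^m)\|_{1}&\preceq K^{-1/2}\eta\bar\nu^m,\qquad
  \|\ee_{\ell'}(X^j_s(w))\|_q\preceq K^{-1/2}\eta .
\end{aligned}
\end{equation}
For $Q_T$ and $Q_{t_0}$ in place of $X_s^j$, these bounds follow from \eqref{4.union}, \eqref{4.scale}, \eqref{4.sharp}, and \eqref{4.high}. The same inequalities give these bounds for $|D^mR(w)h^m|_L^-$, where $R=\Phi_T-S_T$. Moreover, (H3), (H4), and \eqref{3.flow} imply
$$
  \big\||D^i\Phi_T(w)h^i|_L\big\|_{p_i}+|D^iS_T(w)h^i|_L\preceq\bar\nu^{i-1},\qquad 1\le i\le k.
$$

We expand the $m$th derivatives of $I_s\circ\Phi_T$ and $I_s\circ S_T$ by the chain rule. In their difference, we replace the derivatives of $\Phi_T$ by those of $S_T$ one slot at a time, and we change the base point last. This produces two kinds of terms. In the first kind, one slot contains a derivative of $R$, the other slots contain derivatives of $\Phi_T$ or $S_T$, and the orders add up to $m$. In the second kind, which comes from the base point, one slot contains $R(w)$ and all other slots are deterministic. We apply \eqref{3.flux} with $\alpha_i=1/2$ in the slot containing $R$ and $\alpha_i=0$ elsewhere. The powers of $\bar\nu$ add up to $m$, and H\"older's inequality gives \eqref{4.block}.

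\medskip
{\em Step 3: Proof of {\rm(H2)--(H4)} on the scale $\ell'$.}
Let $|h|_{\ell'}=1$ and $u_j^{(m)}=D^m\Phi_{jT}(u)h^m$. We define the finite numbers
\begin{align*}
  a_m&=\max_{j\le K^2}\sup_xe^{-m|x|/\ell'}\|\mm_\ell(\tau_xu_j^{(m)})\|_{p_m},\\
  \Sigma_m&=\sum_{i=1}^m\bar\nu^i\sum_{\substack{m_1+\cdots+m_i=m\\ m_1,\ldots,m_i\ge1}}a_{m_1}\cdots a_{m_i},\qquad\Sigma_0=1 .
\end{align*}
Differentiate \eqref{4.tele} $m$ times, and let $Z_j$ be the value of $\ee_{\ell'}(\tau_x\,\cdot)$ on the $j$th term. We condition on $\cF_{j-1}$ and use the chain rule, \eqref{4.block}, \eqref{4.union} with $\Lambda=2kL$, and H\"older's inequality:
$$
  \|Z_j\|_{p_m}\preceq K^{-1/2}\ell^{-\kappa/2}\Sigma_me^{m|x|/\ell'},\qquad
  \|\E(Z_j|\cF_{j-1})\|_{p_m}\preceq\eta\Sigma_me^{m|x|/\ell'} .
$$
There are at most $K^2+1$ terms. Since $K^2\eta\le K^{-1/2}\ell^{-\kappa/2}$ and $K^{2/p_m}\preceq1$, Lemma \ref{lem.sum}(i) gives
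\begin{equation}\label{4.Qnew}
  \|\ee_{\ell'}(\tau_xD^mQ_t(u)h^m)\|_{p_m}\preceq K^{-1/2}\ell^{-\kappa/2}\Sigma_me^{m|x|/\ell'},\qquad t\le(\ell')^2 .
\end{equation}
Returning to the scale $\ell$ costs a factor $K^{1/2}$, so
\begin{equation}\label{4.close}
  \big\||\tau_x(u_j^{(m)}-D^mS_{jT}(u)h^m)|_\ell^-\big\|_{p_m}\preceq\ell^{-\kappa/2}\Sigma_me^{m|x|/\ell'} .
\end{equation}

Next, we differentiate $u_{j+1}=\Phi_T^{j+1}(u_j)$. To the term $D\Phi_T^{j+1}(u_j)u_j^{(m)}$ we apply (H3), \eqref{4.close}, and \eqref{3.flow}. To the other terms we apply (H4). For $m\ge1$, this leads to
$$
  a_m\preceq\bar\nu^{m-1}+\ell^{-\kappa/2}\Sigma_m+\ell^{-\kappa/4}a_m+\bar\nu^{-1}(\Sigma_m-\bar\nu a_m).
$$
The expression $\Sigma_m-\bar\nu a_m$ contains only $a_1,\ldots,a_{m-1}$, and the terms with $a_m$ on the right can be absorbed. By induction, $a_m\preceq\bar\nu^{m-1}$ and $\Sigma_m\preceq\bar\nu^m$. Since $(\ell')^\mu=K^{\mu/2}\bar\nu$, we obtain (H2) on the scale $\ell'$ from \eqref{4.Qnew}, and (H4) from \eqref{4.union}.

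For (H3), the constant in the leading term matters. If $j\ge K^2/2$, then \eqref{3.flow} with $\alpha=1/2$ and \eqref{4.close} show that
$$
  \big\||\tau_xu_j^{(1)}|_\ell^-\big\|_p\le e^{|x|/\ell'}\big(C|h|_{\ell'}^-+\ell^{-2\kappa/5}\big).
$$
We apply (H3) to the last two blocks and use $a_1\preceq1$:
$$
  \|\mm_\ell(\tau_xu_{K^2}^{(1)})\|_p\le e^{|x|/\ell'}\big(C\ell^\beta|h|_{\ell'}^-+\ell^{-\kappa/3}\big).
$$
Taking the maximum over $|x|\le\ell'$ inside the norm costs a factor $CK^{\beta/5}$. This proves (H3) on the scale $\ell'$.

\medskip
{\em Step 4: Mean and fluctuation of the flux error.}
For $j\ge3$, we decompose
$$
  \widetilde Q_T^j(u_{j-1})=F(u_{j-2})+\xi_j,\qquad \E(\xi_j|\cF_{j-2})=0 .
$$
We claim that, uniformly in $y\in\R^d$ and $3\le j\le K^2$,
\begin{equation}\label{4.mf}
  \big\||\tau_yF(u_{j-2})|_L\big\|_q\preceq\frac{\ell\eta\bar\nu^2}{j},\qquad
  \big\||\tau_y\xi_j|_L^-\big\|_q\preceq\frac{\ell\eta}{K^{1/2}} .
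\end{equation}

We start with the mean. Let $1\le j\le K^2$. Theorem \ref{thm.pde} gives $|\na v_j|\le C/(\ell\sqrt j)$ and $|\na^2v_j|\le C/(jT)$. Since $\E G_ru_j$ takes values in $\cD$, estimate \eqref{4.close} with $m=0$ shows that
$$
  \operatorname{dist}(v_j(x),\cD)\preceq(\ell/r)^{1/2}\ell^{-\kappa/2}+r/\ell\qquad\mbox{for }r\le\ell .
$$
We choose $r=\ell^{1-\kappa/3}$ and obtain a deterministic $\widehat v\in\cX$ with $\|\widehat v-v_j\|_\infty\le\ell^{-\kappa/4}$. We expand $F(\widehat v)(x)$ to second order around the constant $c=\widehat v(x)$, $x\in\Z^d$. With $P=\na v_j(x)$, we have
$$
  |\tau_x\widehat v-c|_{2k\rho}\preceq j^{-1/2},\qquad |\tau_x\widehat v-c-\lambda_P|_{2k\rho}\preceq j^{-1},
$$
because $\ell^{-\kappa/4}\le K^{-2}\le1/j$. Thus \eqref{4.F} and \eqref{4.cancel} yield $|F(\widehat v)(x)|\preceq\ell\eta\bar\nu^2/j$.

The first block in the definition of $F$ allows us to return from $\widehat v$ to $u_j$. By \eqref{4.sharp} and (H3), for all $w\in\cX$,
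$$
  |(DF(w)h)(0)|\preceq\ell\eta\bar\nu\sup_xe^{-|x|/(2\rho)}\big(|\tau_xh|_\ell^-+\ell^{-\kappa/4}|\tau_xh|_\ell\big).
$$
We take $h=u_j-\widehat v$ and use \eqref{4.close} again to find that $\|F(u_j)(x)-F(\widehat v)(x)\|_q\preceq\ell\eta\bar\nu\ell^{-\kappa/4}$. By \eqref{4.reg}, the oscillation of $F(w)$ on a unit cube is $\preceq\ell^{1/2}\eta$. The first bound in \eqref{4.mf} now follows from \eqref{4.union}.

For the fluctuation, we condition on $\cF_{j-2}$. Then $\xi_j$ is a centered function of the noise in two blocks, and $\|\xi_j(y)\|_q\preceq\ell\eta$ by \eqref{4.sharp} and \eqref{4.reg}. We show that $\xi_j(y)$ hardly depends on distant noise. By \eqref{4.high} and \eqref{3.flux},
$$
  \|\ee_\ell(D\cJ_t(w)h)\|_q\le C|h|_\ell,\qquad \big\||D\Phi_t(w)h|_{2\ell}\big\|_q\preceq\ell^{1/2}|h|_{4\ell}\qquad\mbox{for }t\le T .
$$
The second bound follows from the first one, since step functions satisfy $|g|_{2\ell}\le C|G_rg|_{2\ell}$ for a small fixed $r$.

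Now resample the noise at all sites at distance more than $\rho$ from $y$, one time slice after the other. Resampling one slice changes the current in that step and the next state by bounded amounts, supported at distance at least $\rho/2$ from $y$. The later noise is independent of both versions of that state. By the last display, \eqref{4.high}, and \eqref{4.reg}, the value $\xi_j(y)$ changes by at most $\ell^Ce^{-\rho/(8\ell)}$ in $L^q$. Summing over the $2T$ slices gives a total change of at most $\ell^{-10}$.

We partition $\R^d$ into cubes of side $3\rho$. On each cube, we replace $\xi_j$ by its conditional expectation given the noise within distance $\rho$ of that cube. The error is at most $\ell^{-10}$ in $L^q$. The cubes fall into $2^d$ families, and within each family the new fields are independent and centered. Lemma \ref{lem.sum}(ii) gives
$$
  \|G_r\xi_j(y)\|_q\preceq\ell\eta\min\{1,\rho/r\}^{d/2}+\ell^{-10}\preceq\ell\eta\min\{1,\ell/r\}^{1/2},\qquad r\le\ell' .
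$$
The second bound in \eqref{4.mf} follows from Lemma \ref{lem.besov}.

\medskip
{\em Step 5: Proof of {\rm(H1)} on the scale $\ell'$.}
We call $j$ an inner index if $K^{2/5}\le j\le j_*-1$. By \eqref{4.block}, the other terms in \eqref{4.tele} contribute $\preceq K^{2/5}K^{-1/2}\eta=K^{-1/10}\eta$ to $\|\ee_{\ell'}(Q_t(u))\|_q$.

For an inner index, set $i=j_*-j\ge1$ and $s=t-jT\ge iT$. We write $Q_j=Q_T^j(u_{j-1})$ and $R_j=\diver Q_j$, and introduce the deterministic linear operator
$$
  \cM_jY=Y+DI_s(v_j)\diver Y .
$$
Then $X_s^j(u_{j-1})=\cM_j\widetilde Q_j+(Q_j-\widetilde Q_j)+N_j$, where
$$
  N_j=\int_0^1\big(DI_s(u_j-\theta R_j)-DI_s(v_j)\big)R_j\dd\theta .
$$

The field $Q_j-\widetilde Q_j=\int_0^{4T}(\na\diver-\Delta)e^{s'\Delta}Q_j\dd s'$ is divergence free. Moving both derivatives to the kernel of $G_{\ell'}$, we find that $\|\ee_{\ell'}(Q_j-\widetilde Q_j)\|_q\preceq K^{-3}\eta$.

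For $N_j$, we use \eqref{3.flux} with $(\alpha_1,\alpha_2)=(1/2,1/4)$ and $|h|_{L,1/4}\le C(|h|_L|h|_L^-)^{1/2}$. Since all states are bounded,
$$
  \ee_{\ell'}(N_j)\le CK^{1/4}\bar\nu|R_j|_L^-Z^{1/2},\qquad Z=|R_j|_L^-+|u_j-v_j|_L^-\le C .
$$
By \eqref{4.high} and \eqref{4.Qnew}, $\|Z\|_p\preceq\ell^{-\kappa/2}$, so $\mathbb P(Z>\ell^{-\kappa/4})\le\ell^{-\kappa p/5}$. Consequently,
$$
  \|\ee_{\ell'}(N_j)\|_q\preceq K^{1/4}\bar\nu\big(\eta\ell^{-\kappa/8}+\ell^{-\kappa k/5}\big)\le K^{-3}\eta .
$$
After summation over $j$, these two kinds of terms contribute $\preceq K^{-1}\eta$.

It remains to treat $\cM_j\widetilde Q_j$. Differentiating the translation invariance of the flow, we obtain
$$
  DI_s(v_j)\diver Y=\sum_{l=1}^d\Big(\pa_l\big(DI_s(v_j)Y_l\big)-D^2I_s(v_j)[\pa_lv_j,Y_l]\Big),
$$
and the same identity for $S_s$. This holds for smooth $Y$, and it extends by mollification and \eqref{3.flow} to bounded $Y$ with bounded divergence. Note that $\diver\cM_jY=DS_s(v_j)\diver Y$. Hence, for $\alpha\in\{0,1/2\}$ and $r\le\ell'$, estimate \eqref{3.flow} yields
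\begin{align}
  (\ell')^{-1}|G_{\ell'/2}\cM_jY(y)|&\le\frac{C\bar\nu}{\ell\sqrt j}\,|\tau_yY|_{L,\alpha},\label{4.M1}\\
  |G_r\diver\cM_jY(y)|&\le\frac C\ell\bigg(\frac1{r/\ell+\sqrt i}+\frac{\bar\nu}{\sqrt j}\bigg)\bigg(\frac{K^2}i\bigg)^{\alpha/2}|\tau_yY|_{L,\alpha}.\label{4.M2}
\end{align}
In the sums below, $j$ runs over the inner indices. We have
$$
  \sum_j\frac1j\Big(\frac1{\sqrt i}+\frac1{\sqrt j}\Big)\preceq K^{-1/5},\qquad
  \sum_j\frac1{\sqrt i\,(r/\ell+\sqrt i)^2}\le C\min\Big\{1,\frac\ell r\Big\},
$$
where the first bound follows from the Cauchy--Schwarz inequality.

For the mean, we take $\alpha=0$ and use \eqref{4.mf}, the triangle inequality, and Lemma \ref{lem.besov}:
$$
  \Big\|\ee_{\ell'}\Big(\sum_j\cM_jF(u_{j-2})\Big)\Big\|_q\preceq\eta\bar\nu^3K^{-1/5}.
$$
For the fluctuation $V=\sum_j\cM_j\xi_j$, we take $\alpha=1/2$. The terms with even $j$ are martingale differences, and so are those with odd $j$. By Lemma \ref{lem.sum}(ii) and \eqref{4.mf}--\eqref{4.M2},
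\begin{align*}
  (\ell')^{-1}\|G_{\ell'/2}V(y)\|_q&\preceq\eta\bar\nu K^{-1/2},\\
  \|G_r\diver V(y)\|_q&\preceq\eta\big(\min\{1,\ell/r\}^{1/2}+\bar\nu K^{-1/10}\big).
\end{align*}
Lemma \ref{lem.besov} turns this into $\|\ee_{\ell'}(V)\|_q\preceq\eta\bar\nu K^{-1/10}$.

Adding all contributions, we arrive at
$$
  \|\ee_{\ell'}(Q_t(u))\|_q\preceq\ell^{-\kappa}\bar\nu^5K^{-1/10}\le\ell^{-\kappa}K^{-9/100}.
$$
The hidden factor is at most $K^{\mu/4}$, so the left-hand side is at most $(K\ell)^{-\kappa}$. This is (H1) on the scale $\ell'$, and Proposition \ref{prop.step} is proved.

\section{Proof of Theorems \ref{thm.hydro} and \ref{thm.loc}}\label{sec.lim}

Let $K_i=\lceil\ell_i^\gamma\rceil$, $\ell_{i+1}=K_i\ell_i$, and $T_i=\ell_i^2$. We take $\ell_0\ge\ell_*$ so large that Lemma \ref{lem.start} applies, $K_{i+1}\ge2K_i$, and $\sum_i\ell_i^{-\kappa/2}\le\delta_0/2$. Then we choose $\eps\le1$ according to that lemma. Proposition \ref{prop.step} yields tensors $A_i$, with $A_0=0$, such that $H(\ell_i,A_i)$ holds for all $i$. They converge in $C^2$ to some $A$, and $\|A-A_i\|_{C^2}\le C\ell_i^{-\kappa/2}$. From now on, $S=S^A$. By (H1), \eqref{4.union}, and Theorem \ref{thm.pde},
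\begin{equation}\label{5.basic}
  \E|\Phi_t(u)-S_tu|_{\ell_i}^-\le C\ell_i^{-\kappa/2},\qquad u\in\cX,\ t\le T_i .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.hydro}]
Let $i$ be minimal with $\ell_i\ge N$. Then $\ell_i\le CN^{1+\gamma}$ and $|\cdot|_N^-\le(\ell_i/N)^{1/2}|\cdot|_{\ell_i}^-$. Thus \eqref{2.hydro} follows from \eqref{5.basic}. For the convergence statement, we apply \eqref{2.hydro} with $N\max\{1,\sqrt\tau\}$ in place of $N$, and use the scale invariance of \eqref{1.pde} and the weak continuity \eqref{3.weak}. Every $\cD$-valued $v_0$ is the weak* limit of its cell averages. Since $\cD$ is closed and convex, $S_\tau v_0$ is $\cD$-valued as well.

By (A4), $\E\cJ_t(c)=0$ for all $c\in\cD$. Translations change $\lambda_P$ only by constants, so $\E D\cJ_t(c)\lambda_P$ is a constant field. Let $T_{i-1}<t\le T_i$. We have $DI_t^{A_i}(c)\lambda_P=t(\sigma+A_i(c))P+O(\ell_i|P|)$, and (H2) with $m=1$ gives
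$$
  \big|t^{-1}\E D\cJ_t(c)\lambda_P-(\sigma+A_i(c))P\big|\le CK_{i-1}^2\ell_i^{\mu-\kappa/2}|P| .
$$
The right-hand side tends to zero, uniformly in $c$ and in $J$. This proves \eqref{2.resp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.loc}]
Let $\Phi_{s,t}$ be the solution map from time $s$ to time $t$. Fix $u\in\cX$ and $T_{i+1}\le t\le T_{i+2}$. Set $c=(S_tu)(0)\in\cD$ and $w=\Phi_{-t,-T_i}(u)$. By \eqref{5.basic} on the scale $\ell_{i+2}$ and by the derivative bounds of Theorem \ref{thm.pde},
$$
  \E|w-c|_{\ell_i}^-\le C(K_iK_{i+1})^{1/2}\ell_i^{-\kappa/2}+C|S_{t-T_i}u-c|_{\ell_i}\le CK_i^{-1}.
$$
We condition on $w$ and integrate (H3) along the segment from $c$ to $w$:
\begin{equation}\label{5.forget}
  \E\big|\Phi_{-t,0}(u)(0)-\Phi_{-T_i,0}(c)(0)\big|\le C\ell_i^\beta K_i^{-1}+C\ell_i^{-\kappa/4}\le CK_i^{-1/2}.
\end{equation}

For constant $u=c$, this shows that $\Phi_{-t,0}(c)(0)$ converges in $L^1(\mathbb P)$, uniformly in $c$. The limit $\Xi_0(0;c)$ is within $CK_i^{-1/2}$ of $\Phi_{-T_i,0}(c)(0)$, and it is continuous in $c$ as an element of $L^1(\mathbb P)$. Shifting the noise defines $\Xi_t(x;c)$. This field is stationary, and it solves \eqref{1.lat} because $J$ is local and continuous. Its mean is $c$ by conservation and translation invariance. Since $K_i^{-1/2}\le t^{-\gamma/5}$, estimate \eqref{1.main} follows from \eqref{5.forget} after a shift in space and time. For $t\le T_1$, it is trivial.

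Finally, let the law of $u_0$ be translation invariant. By the ergodic theorem, $u_0(N\cdot)$ converges weakly* almost surely to a random constant $\bar c\in\cD$. By \eqref{3.weak} with $L=\sqrt t$, we have $(S_tu_0)(x)\to\bar c$ for every $x$. Estimate \eqref{1.main} and the continuity in $c$ show that the law of $u_t$ converges weakly to $\E\pi_{\bar c}$. If the initial law is ergodic, $\bar c$ equals its mean. If it is stationary, it coincides with this mixture. Conversely, every mixture of the $\pi_c$ is translation invariant and stationary.
\end{proof}

\section{A class of population models}\label{sec.ex}

Let $\cD=[0,1]^n$. In each time step and for each $e\in\{\pm e_1,\ldots,\pm e_d\}$, the amount
$$
  u_i(x)\big(1-u_i(x+e)\big)\big(\sigma_i+g_{i,e}(\tau_xu,\tau_x\omega_t)\big)
$$
of species $i$ moves from $x$ to $x+e$. The functions $g_{i,e}$ are local, small in $C^k$, and satisfy $g_{i,-e}(\check u,\check\omega)=g_{i,e}(u,\omega)$. Otherwise they are arbitrary. Since $0\le\sigma_i+g_{i,e}\le1/(2d)$, a site loses at most $u_i(x)$ and gains at most $1-u_i(x)$. After a cutoff outside a neighborhood of $\cD$, Assumptions (A1)--(A4) hold, and Theorems \ref{thm.hydro} and \ref{thm.loc} apply.

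The limit is in general strongly coupled. Let $n=2$, $g_{1,e}=\theta u_2(0)$ with small $\theta\ne0$, and $g_{2,e}=0$. Then $D\Phi_t(c)\lambda_P=\lambda_P$, and \eqref{2.resp} shows that the flux of the first species is
$$
  (\sigma_1+\theta v_2)\na v_1+\theta v_1(1-v_1)\na v_2 .
$$
The corresponding one-form has circulation $-\theta$ along $\pa\cD$, so this flux is not the gradient of a function of $v$. As the convergence in \eqref{2.resp} is uniform, the restriction of $A$ to $\cD$ depends continuously on $J$. Hence the same conclusion holds after adding to $g$ any sufficiently small random terms of the above kind.

\begin{appendix}
\section{Auxiliary results}

We collect the elementary facts used in Section \ref{sec.rg}.

\begin{lemma}[Interpolation]\label{lem.interp}
Let $f$ be a $C^k$ map from $\cX$ to a seminormed space, $\nu\ge1$, and $\zeta>0$. If $\|f(u)\|\le\zeta$ and $\|D^kf(u)h^k\|\le\zeta\nu^k\|h\|_\infty^k$ for all $u\in\cX$ and all $h$, then $\|D^mf(u)h^m\|\le C\zeta\nu^m\|h\|_\infty^m$ for $0\le m\le k$.
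\end{lemma}

\begin{proof}
Let $\cD$ contain the ball of radius $r$ around $c_0$. For $\|g\|_\infty\le r$ and $h=c_0-u+g$, the segment $u+\theta h$, $0\le\theta\le1$, lies in $\cX$. Taylor's formula at $k$ equidistant points of $[0,1/\nu]$ gives $\|D^mf(u)h^m\|\le C\zeta\nu^m$. The $m$th difference of this polynomial in $h$, with step $g/m$, equals $m!\,m^{-m}D^mf(u)g^m$.
\end{proof}

\begin{lemma}[Smoothing]\label{lem.smooth}
Let $1\le\nu\le\bar\nu$, and let $B\in C^{k-1}(\cD)$ satisfy $|D^mB|\le\zeta\nu^m$ for $m\le k-1$. Then there exists $\widehat B\in C_b^\infty(\R^n)$ with $|D^m\widehat B|\le C_m\zeta\bar\nu^m$ for all $m$ and $|B-\widehat B|\le C\zeta(\nu/\bar\nu)^{k-1}$ on $\cD$.
\end{lemma}

\begin{proof}
Take the Taylor polynomials of degree $k-2$ at the points of a maximal $1/\bar\nu$-separated subset of $\cD$, and glue them by a partition of unity on the scale $1/\bar\nu$.
\end{proof}

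\begin{lemma}[Sums of random variables, see \cite{Bur73}]\label{lem.sum}
Let $2\le s<\infty$.

{\rm(i)} If $Z_j\ge0$ are adapted to $(\cF_j)$, then
$$
  \Big\|\sum_jZ_j\Big\|_s\le C_s\bigg(\sum_j\|\E(Z_j|\cF_{j-1})\|_s+\Big(\sum_j\|Z_j\|_s^s\Big)^{1/s}\bigg).
$$

{\rm(ii)} If $Z_j$ are martingale differences, then $\|\sum_jZ_j\|_s\le C_s(\sum_j\|Z_j\|_s^2)^{1/2}$.
\end{lemma}

\begin{proof}
In (i), the partial sums $U_j$ satisfy $U_j^s-U_{j-1}^s\le C_s(U_{j-1}^{s-1}Z_j+Z_j^s)$. We take expectations, condition on $\cF_{j-1}$ in the first term, sum over $j$, and apply the H\"older and Young inequalities. Part (ii) follows from Burkholder's square function inequality and the triangle inequality in $L^{s/2}$.
\end{proof}

\begin{lemma}[From moments to weak norms]\label{lem.besov}
Let $g$ be a bounded random field on $\R^d$, $L>0$, and $q>2d$. Then
\begin{align*}
  \big\||g|_L^-\big\|_q&\le C\sum_{i\ge1}2^{-i(1/2-d/q)}\sup_y\|G_{2^{-i}L}\,g(y)\|_q,\\
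  \big\||G_Lg|_L\big\|_q&\le C\sup_y\|G_{L/2}\,g(y)\|_q .
\end{align*}
\end{lemma}

\begin{proof}
Let $r'=2^{-i}L$ and $2r'\le r\le4r'$. Splitting off $G_{r'}$ from $G_r$ and applying H\"older's inequality to the remaining convolution, we find that
$$
  |G_rg|_L^q\le C(r')^{-d}\int_{\R^d}e^{-q|y|/L}|G_{r'}g(y)|^q\dd y .
$$
Taking expectations gives the second bound for $i=1$. Summing over $i$ gives the first one.
\end{proof}

\end{appendix}

\end{document}
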